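\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assu}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Pc}{\mathbf P_c}
\newcommand{\Pd}{\mathbf P_d}
\newcommand{\bU}{\mathbf U}
\newcommand{\bG}{\mathbf G}
\newcommand{\bF}{\mathbf F}
\newcommand{\bff}{\mathbf f}
\newcommand{\vt}{\vartheta}
\newcommand{\cK}{\mathcal K}
\newcommand{\jt}{\langle t\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Energy Transfer without the Fermi Golden Rule Hypothesis\\ in Cubic Klein--Gordon Equations}
\author{Claude}
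\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study small solutions of the cubic Klein--Gordon equation in three dimensions when the linear part has one bound state, of frequency $\omega$ below the mass $m$, and no threshold resonance. The known sharp decay rates of the bound state assume that Fermi's Golden Rule holds at the lowest possible order. We remove this hypothesis for every radial Schwartz potential with $3\omega>m$, by proving that a Golden Rule of some finite order $K$ always holds. All small localized solutions, radial or not, then scatter, and the amplitude of the resonance-dominated ones is asymptotic to $(4K\gamma t)^{-1/(4K)}$ with $\gamma>0$. The order $K$ can exceed one, and then the $t^{-1/4}$ law of Soffer and Weinstein is false.

For non-radial potentials, and in the weak resonance regime of Lei, Liu and Yang, we prove the same law under the weaker hypothesis that $K$ is finite. The proof of finiteness combines the global continuation of a hypothetical family of breathers, an analysis of its singularities in the complex frequency, and a congruence modulo primes.
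\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}
A bound state of a linear dispersive equation usually does not survive a nonlinear perturbation. Its harmonics reach the continuous spectrum and slowly carry its energy to infinity. The basic model for this effect is
\begin{equation}\label{NLKG}
\begin{cases}
\partial_t^2u-\Delta u+m^2u+V(x)u=\lambda u^3,& x\in\R^3,\quad \lambda\in\R\setminus\{0\},\\
u(0)=u_0,\quad \partial_tu(0)=u_1,
\end{cases}
\end{equation}
with $u$ real. We write $H=-\Delta+V+m^2=B^2$ and assume the following throughout.

\begin{assu}\label{assu}
(V1) $V$ is a real Schwartz function.\\
(V2) Zero is neither an eigenvalue nor a resonance of $-\Delta+V$.\\
(V3) $H$ has exactly one eigenvalue $\omega^2$, with $0<\omega<m$ and normalized eigenfunction $\varphi>0$.
\end{assu}

Soffer and Weinstein \cite{SW} treated the case $3\omega>m$. They showed that the $\varphi$-component of a small localized solution is $O(t^{-1/4})$, provided that the Fermi Golden Rule condition
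\begin{equation}\label{FGR}
\Im\big\langle (H-9\omega^2-i0)^{-1}\varphi^3,\varphi^3\big\rangle>0
\end{equation}
holds. Lei, Liu and Yang \cite{LLY} extended this to
\begin{equation}\label{window}
(2N-1)\omega<m<(2N+1)\omega,\qquad N\ge1.
\end{equation}
They obtained upper and lower bounds of order $t^{-1/(4N)}$, assuming the analogue of \eqref{FGR} for the harmonic $2N+1$.

The hypothesis is a real restriction. For a radial potential, \eqref{FGR} says that one real oscillatory integral does not vanish, and this integral can change sign as $m$ varies. At such a zero one must pass to the next order in the amplitude, where the coefficient could vanish again. If all the coefficients vanished, the bound state could persist as a family of breathers, that is, of localized time-periodic solutions. There would then be no decay at all. Our main purpose is to exclude this.

\subsection{Related Works}
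The nonlinear Golden Rule goes back to Sigal \cite{Si}. Bambusi and Cuccagna \cite{BC} proved scattering in the energy space for any number of eigenvalues, and An and Soffer \cite{AS} proved lower bounds in the setting of \cite{SW}. Sharp rates are known for several eigenvalues \cite{LLY2} and for quadratic nonlinearities \cite{LP}. Each of these works assumes a Golden Rule at leading order. For recent results in lower dimensions see \cite{CDKP,Fan}. Inagaki and Murakami \cite{IM} study zeros of the leading coefficient in a related radial model, formally and numerically, and predict slower damping there.

Families of breathers have been studied mostly on the line and without a potential. Kichenassamy \cite{Ki} expanded breathers in decaying exponentials and used the poles of the coefficients as obstructions. Birnir, McKean and Weinstein \cite{BMW} and Denzler \cite{De1,De2} proved rigidity of the sine-Gordon family, and \cite{De2} uses number theory to show that a resonant term is non-zero. We owe to these works the idea of looking for an obstruction in the complex frequency. They concern explicit or formal families, whereas ours is large, not explicit, and depends on an arbitrary potential. See \cite{GGSZ} for individual small breathers on the line.

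\subsection{Main Result}
Let $\Pd$ be the projection onto $\varphi$ and $\Pc=1-\Pd$. Define $R\ge0$ and $\theta$ by
$\langle u,\varphi\rangle-i\omega^{-1}\langle \partial_tu,\varphi\rangle=Re^{i(\omega t+\theta)}$, so that
\[
u(t,x)=R(t)\cos(\omega t+\theta(t))\varphi(x)+\eta(t,x),\qquad \eta=\Pc u .
\]

\begin{thm}\label{main}
Let $V$ be radial and satisfy Assumption \ref{assu}, and let $3\omega>m$. Then there are an integer $K\ge1$ and a number $\gamma>0$ with the following property. For each $C_0>0$ there are $\epsilon_0,C>0$ such that, if
\[
\epsilon:=\|u_0\|_{W^{2,2}\cap W^{2,1}}+\|u_1\|_{W^{1,2}\cap W^{1,1}}\le\epsilon_0,
\]
the solution of \eqref{NLKG} satisfies the following as $t\to\pm\infty$.

\smallskip\noindent
{\rm(i)} It converges in $H^1\times L^2$ to a solution of $\partial_t^2v+Hv=0$ with $\Pd v=0$, and
\[
R(t)\le C\epsilon(1+\epsilon^{4K}|t|)^{-\frac1{4K}},\qquad \|\eta(t)\|_{L^8}=O(|t|^{-\frac3{4K}}).
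\]
Moreover $(4K\gamma|t|)^{1/(4K)}R(t)$ tends to $0$ or to $1$.

\smallskip\noindent
{\rm(ii)} If the data are non-zero and
\begin{equation}\label{data}
\|\Pc u_0\|_{W^{2,2}\cap W^{2,1}}+\|\Pc u_1\|_{W^{1,2}\cap W^{1,1}}\le C_0R(0),
\end{equation}
then the limit is $1$, $\theta(t)=O(|t|^{1-\frac1{2K}})$, and for all $t$
\[
\frac{C^{-1}R(0)}{(1+4K\gamma R(0)^{4K}|t|)^{\frac1{4K}}}\le R(t)\le\frac{CR(0)}{(1+4K\gamma R(0)^{4K}|t|)^{\frac1{4K}}}.
\]
\end{thm}

No Golden Rule is assumed, $\lambda$ may have either sign, and the data need not be radial. The constants $K$ and $\gamma$ come from a finite recursion (Definition \ref{defK}). That recursion defines an \emph{order of resonance} $K\in\{N,N+1,\dots,\infty\}$ for every potential and every $N$. The dynamical part of the proof works in this generality.

\begin{thm}\label{dyn}
Let $V$, radial or not, satisfy Assumption \ref{assu} and \eqref{window} for some $N\ge1$. If $K<\infty$, then {\rm(i)} and {\rm(ii)} hold.
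\end{thm}

\begin{rem}
The hypotheses of \cite{SW,LLY} correspond to the case $K=N$. The exponent in Theorem \ref{main} must be allowed to depend on the equation: Appendix \ref{appB} gives a radial $V\in C_c^\infty$ with $3\omega>m$ and $K\ge2$. Condition \eqref{data} is the restriction to resonance-dominated solutions used in \cite{LLY}.
\end{rem}

\begin{rem}
We do not prove that $K<\infty$ when $N\ge2$, or for general non-radial potentials, so Theorem \ref{dyn} remains conditional there. Our argument needs the tail of a breather to be described by a single amplitude. We do not treat the thresholds $m=(2N+1)\omega$. We also take $V$ Schwartz, while \cite{SW,LLY} state finite smoothness and decay conditions.
\end{rem}

\subsection{Outline of Proof}
We try to build a periodic solution as a power series in its amplitude $\rho$, with Schwartz coefficients. By definition, the first obstruction occurs at order $\rho^{2K+1}$. The truncated series is a refined profile in the sense of Cuccagna and Maeda \cite{CM,CMS}, and it replaces the normal form of \cite{BC,LLY}. Modulation around it gives $\dot\rho\approx-\gamma\rho^{4K+1}$, which leads to Theorem \ref{dyn}. The radiation is controlled by an $L^8$ norm and a weighted norm, much as in \cite{LLY}.

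Most of the work goes into showing that $K=\infty$ is impossible. There are four steps.

\begin{enumerate}
\item If $K=\infty$, a curve of exact breathers bifurcates from the bound state. Since $K$ does not depend on $\lambda$, we may take the equation to be defocusing.
\item A virial identity gives a priori bounds for defocusing breathers. The curve is real analytic and cannot stop, so its frequency $\Omega$ reaches the edge $m$ of the continuous spectrum.
\item The breathers decay like $Ae^{-\kappa r}/r$, where $\kappa^2=m^2-\Omega^2$. Near $\kappa=0$ we continue the family to complex $\kappa$, up to a segment of the imaginary axis, with $A\ne0$.
\item On that segment, high powers of the tail resonate with the propagating harmonics. Each resonance produces a logarithmic singularity in $\kappa$, with a coefficient independent of $V$. A congruence shows that this coefficient is non-zero for a dense set of resonances. The singularities point in infinitely many independent directions, and the single function $A(\kappa)$ cannot cancel them all.
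\end{enumerate}

The second step is in the spirit of analytic global bifurcation theory \cite{BT}.

\subsection{Structure of the Paper}
Section \ref{sec:pre} collects linear estimates and Section \ref{sec:K} defines $K$ and $\gamma$. Theorem \ref{dyn} is proved in Sections \ref{sec:iso} and \ref{sec:asy}. Section \ref{sec:cont} contains the first two steps above, and Section \ref{sec:sing} contains the complex continuation and the singularity analysis. Section \ref{sec:proof} concludes. The congruence is proved in Appendix \ref{appA}.

\subsection{Notations}
We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ if also $b\lesssim a$. Constants may depend on $V,m,\lambda$. The Schwartz class is $\mathcal S$, the $L^2$ inner product is $\langle\cdot,\cdot\rangle$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. A $2\pi$-periodic function $w(\vt)$ has mean $\oint w$ and Fourier series $\sum w_ke^{ik\vt}$. The Wiener algebra $\mathcal A$ has norm $\sum|w_k|$.

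\section{Preliminary}\label{sec:pre}

\subsection{Linear Dispersive Estimates}
Let $\mathbf S(t)$ be the solution operator of $\partial_t^2v+Hv=0$ on pairs $(v,\partial_tv)$, composed with $\Pc$. Put $\mathcal W^p=W^{2,p}\times W^{1,p}$ and $\|\mathbf h\|_{\mathcal H_\sigma}=\|\langle x\rangle^\sigma\mathbf h\|_{H^1\times L^2}$.

\begin{lem}\label{lin}
For $t\ne0$,
\begin{align}
\|\mathbf S(t)\mathbf h\|_{L^8\times W^{-1,8}}&\lesssim\min(|t|^{-3/8},|t|^{-9/8})\|\mathbf h\|_{\mathcal W^{8/7}},\label{L8}\\
\|\mathbf S(t)\mathbf h\|_{W^{1,4}\times L^4}&\lesssim |t|^{-1/2}\|\mathbf h\|_{\mathcal W^{4/3}},\label{L4}\\
\|\mathbf S(t)\mathbf h\|_{\mathcal H_{-3}}&\lesssim\jt^{-3/2}\|\mathbf h\|_{\mathcal H_3}.\label{loc}
\end{align}
\end{lem}

The first two are the free estimates, transferred by the $W^{k,p}$ boundedness of the wave operators \cite{Ya}; see \cite[Section 2]{SW}. The third is due to Komech and Kopylova \cite{KK}.

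We use them with an elementary fact. If $g>0$ and $g(s)\lesssim(\jt/\langle s\rangle)^{9/8}g(t)$ for $0\le s\le t$, then splitting the integral at $t/2$ gives
\begin{equation}\label{conv}
\int_0^t\min\big((t-s)^{-3/8},(t-s)^{-9/8}\big)g(s)\,ds\lesssim g(t).
\end{equation}

\subsection{Singular Resolvents}
For $E<m^2$, $E\ne\omega^2$, the resolvent $(H-E)^{-1}$ preserves $\mathcal S$. For $E=\omega^2$ it does so on the complement of $\varphi$. Inside the continuous spectrum there is one obstruction.

\begin{lem}\label{solv}
Let $E>m^2$ and let $G\in\mathcal S$ be real. Then $\Im\langle(H-E-i0)^{-1}G,G\rangle\ge0$. If this number is zero, then $(H-E)v=G$ has a unique solution $v\in\mathcal S$, and $v$ is real.
\end{lem}

\begin{proof}
Let $v=(H-E-i0)^{-1}G$. By the limiting absorption principle and elliptic regularity, $F=G-Vv\in\mathcal S$ and $v=(-\Delta+m^2-E-i0)^{-1}F$. So $\Im\langle v,G\rangle=\Im\langle v,F\rangle$ is a positive multiple of the integral of $|\hat F|^2$ over the sphere $|\xi|^2=E-m^2$. If it vanishes, then $\hat v=\hat F/(|\xi|^2+m^2-E)\in\mathcal S$. Uniqueness and reality follow because $H$ has no embedded eigenvalue.
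\end{proof}

\subsection{Global Well-Posedness and Energy Conservation}
For $\mathbf u=(u,v)$ let $\mathcal E(\mathbf u)=\frac12\langle Hu,u\rangle+\frac12\|v\|_2^2-\frac\lambda4\|u\|_4^4$. This energy is conserved and is coercive near zero. By the standard local theory, the data in Theorem \ref{main} therefore give a global solution $\mathbf u=(u,\partial_tu)\in C(\R;H^2\times H^1)$ with $\|\mathbf u(t)\|_{H^1\times L^2}\lesssim\epsilon$. By time reversal we consider only $t\ge0$.

\section{The Order of Resonance}\label{sec:K}
Assume \eqref{window}. We look for a formal solution of $\Omega^2\partial_\vt^2U+HU=\lambda U^3$ of the form
\begin{equation}\label{formal}
U=\sum_{j\ge1}\rho^jU_j,\qquad U_j=\sum_{1\le k\le j}U_{jk}(x)\cos k\vt,\qquad \Omega^2=\omega^2+\sum_{j\ge3}\nu_j\rho^{j-1},
\end{equation}
where $j,k$ are odd, $U_{11}=\varphi$, and $U_{j1}\perp\varphi$ for $j\ge3$. At order $\rho^j$ the equation is
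\begin{equation}\label{rec}
(\omega^2\partial_\vt^2+H)U_j=\nu_j\varphi\cos\vt+\sum_{k\le j}G_{jk}\cos k\vt ,
\end{equation}
where
\[
\sum_kG_{jk}\cos k\vt=\lambda\sum_{j_1+j_2+j_3=j}U_{j_1}U_{j_2}U_{j_3}-\sum_{3\le i<j}\nu_i\partial_\vt^2U_{j+1-i}.
\]
Suppose that the lower orders have been solved in $\mathcal S$, and put
\[
\Gamma_j=\sum_{k\omega>m}k\,\Im\big\langle(H-k^2\omega^2-i0)^{-1}G_{jk},G_{jk}\big\rangle\ge0 .
\]
The harmonics with $k\omega<m$ in \eqref{rec} are uniquely solvable in $\mathcal S$, with $\nu_j=-\langle G_{j1},\varphi\rangle$. By Lemma \ref{solv}, so are the others if $\Gamma_j=0$.

\begin{defn}\label{defK}
$K$ is the first integer with $\Gamma_{2K+1}>0$, and $\gamma=\Gamma_{2K+1}/(2\omega)$. If there is no such integer, $K=\infty$.
\end{defn}

Clearly $K\ge N$. Since $G_{33}=\lambda\varphi^3/4$, condition \eqref{FGR} means $K=1$. The functions $G_{jk}$ are homogeneous in $\lambda$, so $K$ does not depend on $\lambda$. By uniqueness, all coefficients are radial if $V$ is.

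\section{Isolation of the Key Resonant Terms}\label{sec:iso}
In this section and the next, $K<\infty$. Let $z=\rho e^{i\vt}\in\C\simeq\R^2$, $G_k=\Pc G_{2K+1,k}$, and
\[
G(z)=\rho^{2K+1}\sum_{k\omega>m}G_k\cos k\vt .
\]
Solve \eqref{rec} for $j=2K+1$ after removing the terms $G_k\cos k\vt$, $k\omega>m$, and truncate \eqref{formal} at this order. Then $U$ and $G$ are polynomials in $z,\bar z$, and $\bU(z)=(U,\Omega\partial_\vt U)$ is smooth near $0$ with values in $\mathcal S^2$.

Equation \eqref{NLKG} reads $\dot{\mathbf u}=\bF(\mathbf u)$, with $\bF(u,v)=(v,-Hu+\lambda u^3)$. By construction,
\[
\bF(\bU)=D\bU\,(i\Omega z)+(0,G)+O(\rho^{2K+3})\quad\text{in }\mathcal S^2 .
\]
Let $\sigma(\mathbf a,\mathbf b)=\langle a_1,b_2\rangle-\langle a_2,b_1\rangle$. Then $D\mathcal E(\mathbf u)\mathbf h=\sigma(\bF(\mathbf u),\mathbf h)$, so $\sigma(D\bF\,\mathbf a,\mathbf b)$ is symmetric in $\mathbf a,\mathbf b$. For small $z$ the form $\sigma$ is non-degenerate on the range of $D\bU(z)$. Hence we can write
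\begin{equation}\label{split}
\bF(\bU)=D\bU\,Y+\bG,\qquad\sigma(\bG,D\bU\,\xi)=0\quad\text{for all }\xi\in\C .
\end{equation}
Since $G_k\perp\varphi$, we have $Y=i\Omega z+O(\rho^{2K+3})$ and $\bG=(0,G)+O(\rho^{2K+3})$, with smooth remainders.

The implicit function theorem gives a decomposition of the solution,
\begin{equation}\label{orth}
\mathbf u=\bU(z)+\bff,\qquad\sigma(\bff,D\bU(z)\xi)=0\quad\text{for all }\xi,\qquad |z|+\|\bff\|_{H^1\times L^2}\lesssim\epsilon .
\end{equation}
Let $f$ be the first component of $\bff$, let $\zeta=\dot z-Y(z)$, and let $\mathbf N=(0,3\lambda Uf^2+\lambda f^3)$. Then
\begin{equation}\label{eqf}
\dot\bff=D\bF(\bU)\bff+\bG-D\bU\,\zeta+\mathbf N .
\end{equation}
We measure the radiation by
\[
X(t)=\|\bff\|_{L^8\times W^{-1,8}},\qquad Z(t)=\|\langle x\rangle^{-3}f\|_{H^1}.
\]

\begin{lem}\label{mod}
We have $|\zeta|\lesssim(\rho+X)^2X$ and
\[
\frac d{dt}\mathcal E(\bU(z))=\omega\langle\partial_\vt G,f\rangle+O\big(\rho^{2K+3}X+(\rho+X)^2X^2\big).
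\]
\end{lem}

\begin{proof}
By the symmetry of $\sigma(D\bF\,\cdot,\cdot)$, the derivative of \eqref{split}, and \eqref{orth},
\[
\sigma(D\bF(\bU)\bff,D\bU\xi)=\sigma\big(D^2\bU(Y,\xi)+D\bG\,\xi,\bff\big).
\]
Differentiating the orthogonality condition in time therefore gives
\begin{equation}\label{modeq}
\sigma(D\bU\zeta,D\bU\xi)+\sigma(D^2\bU(\zeta,\xi),\bff)=\sigma(D\bG\,\xi,\bff)+\sigma(\mathbf N,D\bU\xi).
\end{equation}
This proves the bound on $\zeta$. By \eqref{split}, $\frac d{dt}\mathcal E(\bU)=\sigma(D\bU\,Y,D\bU\zeta)$. Now take $\xi=Y$ in \eqref{modeq} and use $D\bG\,Y=(0,\omega\partial_\vt G)+O(\rho^{2K+3})$.
\end{proof}

\section{Asymptotic Behavior and Error Estimates}\label{sec:asy}
Let $\epsilon>0$ and put
\[
y(t)=(\epsilon^{-4K}+t)^{-\frac1{4K}},\qquad g(t)=\epsilon\jt^{-9/8}+y^2\jt^{-1/2}.
\]
Then $y\le\epsilon$, $y^{2K}\lesssim\jt^{-1/2}$, and $y^{2K+1}+g\lesssim\epsilon\jt^{-1/2}\lesssim y$. Estimate \eqref{conv} applies to $y^{2K+1}$, $g$ and $\jt^{-1/2}$. We make the bootstrap assumption
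\begin{equation}\label{boot}
\rho(t)\le C_*y(t),\qquad0\le t\le T.
\end{equation}
Implicit constants may depend on $C_*$ but not on $T$, and $\epsilon$ is small in terms of $C_*$.

\subsection{Dynamics of $f$}
\begin{prop}\label{propf}
On $[0,T]$ we have $X\lesssim y^{2K+1}+g$, $Z\lesssim\epsilon\jt^{-1/2}$, and, for each $l$,
\begin{equation}\label{freeze}
\langle f,G_l\rangle=\rho^{2K+1}\sum_{k\omega>m}\Re\Big[e^{-ik\vt}\big\langle(H-k^2\omega^2-i0)^{-1}G_k,G_l\big\rangle\Big]+O(g).
\end{equation}
\end{prop}

\begin{proof}
By \eqref{orth}, $\Pd\bff=O(\rho^2X)$, so it suffices to estimate $\Pc\bff$. From \eqref{eqf},
\begin{equation}\label{duh}
\Pc\bff(t)=\mathbf S(t)\bff(0)+\int_0^t\mathbf S(t-s)\big[(0,G)+\mathbf E+(0,\lambda f^3)\big]ds,
\end{equation}
where $\mathbf E=\bG-(0,G)-D\bU\zeta+(0,3\lambda U^2f+3\lambda Uf^2)$. H\"older's inequality, Lemma \ref{mod} and $\|f\|_{H^1}\lesssim\epsilon$ give
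\begin{gather*}
\|\mathbf E\|_{\mathcal W^{8/7}\cap\mathcal H_3}\lesssim\rho^{2K+3}+(\rho+X)^2(X+Z),\\
\|f^3\|_{W^{1,8/7}}\lesssim\|f\|_{H^1}\|f\|_{16/3}^2\lesssim\epsilon^{4/3}X^{5/3},\qquad\|f^3\|_{W^{1,4/3}}\lesssim\epsilon X^2 .
\end{gather*}
The free term contributes $O(\epsilon\jt^{-9/8})$ to $X$ and $O(\epsilon\jt^{-1/2})$ to $Z$. For $t\le1$ this uses the $H^2\times H^1$ norm of the data.

Suppose that $X\le\Lambda(y^{2K+1}+g)$ and $Z\le\Lambda\epsilon\jt^{-1/2}$ up to some time, with $\Lambda\ge1$. Then
\[
\|\mathbf E\|_{\mathcal W^{8/7}\cap\mathcal H_3}+\|f^3\|_{W^{1,8/7}}\lesssim\Lambda^3\epsilon g .
\]
Also $\int X^2\,dt+\sup\jt X^2\lesssim\Lambda^2\epsilon^2$, so $\int_0^t(t-s)^{-1/2}X^2ds\lesssim\Lambda^2\epsilon^2\jt^{-1/2}$. To bound $X$, apply \eqref{L8} to \eqref{duh}. To bound $Z$, apply \eqref{L4} to the term $f^3$ and \eqref{loc} to the other sources. By \eqref{conv}, both bounds hold with $\Lambda$ replaced by $C(1+\Lambda^3\epsilon)$. A continuity argument proves the first two claims, and also
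\[
\Big\|f(t)-\int_0^t\frac{\sin\tau B}BG(z(t-\tau))\,d\tau\Big\|_8\lesssim g(t).
\]

Let $p_k=\rho^{2K+1}e^{-ik\vt}$, which is a monomial in $z,\bar z$. Since $|\dot z-i\omega z|\lesssim y^3$,
\[
|p_k(t-\tau)-e^{ik\omega\tau}p_k(t)|\lesssim y(t)^{2K+1}\min(1,y(t)^2\tau),\qquad0\le\tau\le t/2.
\]
The kernel $\langle B^{-1}\sin(\tau B)G_k,G_l\rangle$ is $O(\langle\tau\rangle^{-3/2})$ by \eqref{loc}. Its integral against $e^{ik\omega\tau}$ over $(0,\infty)$ is the resolvent term in \eqref{freeze}. Replacing $p_k(t-\tau)$ by $e^{ik\omega\tau}p_k(t)$ for $\tau\le t/2$ costs $O(y^{2K+2})$. The range $\tau>t/2$ contributes $O(y^{2K+1}\jt^{-1/2})$ to either integral. Both errors are $O(g)$.
\end{proof}

\subsection{Dynamics of $z$}
\begin{proof}[Proof of Theorem \ref{dyn}]
Inserting \eqref{freeze} into Lemma \ref{mod} gives
\[
\frac d{dt}\mathcal E(\bU)=\rho^{4K+2}\big(-\omega^2\gamma+P'(\vt)\big)+O(y^{2K+1}g+y^2g^2),
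\]
where $\rho^{4K+2}P(\vt)$ is a polynomial in $z,\bar z$. The quantity
$I=2\omega^{-2}\big(\mathcal E(\bU)-\omega^{-1}\rho^{4K+2}P\big)=\rho^2+O(\rho^4)$ therefore satisfies
\[
\dot I=-2\gamma\rho^{4K+2}+\mathcal R,\qquad\int_t^T|\mathcal R|\lesssim\int_t^\infty(y^{2K+1}g+y^2g^2)\lesssim y(t)^3 .
\]
Set $h=y^{-2}\big(I+\int_t^T\mathcal R\big)=\rho^2/y^2+O(y)$ and $\tau=\log(\epsilon/y)$. Since $d\tau/dt=y^{4K}/(4K)$,
\begin{equation}\label{logistic}
\frac{dh}{d\tau}=2h-8K\gamma h^{2K+1}+O(\epsilon e^{-\tau}).
\end{equation}
Let $h_*=(4K\gamma)^{-1/(2K)}$. For small $\epsilon$ we have $h(0)\le C_1$, with $C_1$ independent of $C_*$, and \eqref{logistic} gives $h\le\max(C_1,2h_*)$. This improves \eqref{boot} if $C_*$ is large, so we may take $T=\infty$.

Since $h\ge-O(y)$, equation \eqref{logistic} forces $h\to0$ or $h\to h_*$. Under \eqref{data} we have $R(0)\approx\epsilon$, so $h(0)\ge c(C_0)>0$. Then $h\ge\min(c(C_0),h_*/2)$ for all time, and $h\to h_*$.

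We have $Re^{i(\omega t+\theta)}=z+O(y^3)$ and $\|\eta\|_8\lesssim\rho^3+X$, which gives the claims on $R$ and $\eta$. Also $|\frac d{dt}(Re^{i\theta})|\lesssim|\langle u^3,\varphi\rangle|\lesssim y^3$, so $|\dot\theta|\lesssim y^2$ under \eqref{data}.

Finally, $\|f^3\|_2\lesssim X^{8/3}\in L^1_t$ and $(0,G)+\mathbf E\in L^2_t\mathcal H_3$. Expanding the square of the linear energy norm and using \eqref{loc} gives $\|\int\mathbf S(-s)\mathbf h(s)\,ds\|_{H^1\times L^2}\lesssim\|\mathbf h\|_{L^2_t\mathcal H_3}$. By \eqref{duh}, $\mathbf S(-t)\bff(t)$ converges in $H^1\times L^2$. As $\bU(z)$ and $\Pd\bff$ tend to zero, the solution scatters.
\end{proof}

\section{Continuation of Breathers}\label{sec:cont}
From now on $V=V(r)$ is radial and $3\omega>m$. We rescale so that $m=1$, take $\lambda=-1$, and put $\kappa_0=\sqrt{1-\omega^2}$. The function $w(r,\Omega t)/r$ solves \eqref{NLKG} for $r>0$ when
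\begin{equation}\label{E}
\partial_r^2w=\Omega^2\partial_\vt^2w+(1+V)w+r^{-2}w^3,\qquad\Omega^2=1-\kappa^2 .
\end{equation}
We regard \eqref{E} as an evolution equation in $r$, for complex functions with only odd harmonics in $\vt$. In Fourier coefficients,
\[
w_k''+\beta_k^2w_k=(Vw+r^{-2}w^3)_k,\qquad\beta_k^2=k^2-1-k^2\kappa^2 .
\]
We solve it separately on each side of a large radius $r_0$. The Cauchy data $d=(d^0,d^1)=(w,\partial_rw)|_{r=r_0}$ are measured in the space $\mathcal B$ with norm $\sum e^{|k|/2}(|d_k^0|+|d_k^1|)$.

\subsection{The Exterior Problem}
Let $\mathcal D=\{\Re\kappa\ge0,\ |\kappa|<2\}$. We call a function \emph{holomorphic up to the boundary} if it is continuous for $\Re\kappa\ge0$, holomorphic in $\kappa$ for $\Re\kappa>0$, and holomorphic in any other parameters. Define
\[
|w|_r=\sum_ke^{|k|(1+(r-r_0)\Re\kappa)}|w_k(r)|,\qquad(\cK F)_k(r)=\int_r^\infty\frac{\sin\beta_k(r'-r)}{\beta_k}F_k(r')\,dr' .
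\]
For $r\ge r_0$ the norm is submultiplicative. The function $2(\Re\sqrt\xi)^2=|\xi|+\Re\xi$ is non-decreasing in $\Re\xi$, so $|\Im\beta_k|\le|k|\Re\kappa$. If $|k|\ge3$, then either $|\beta_k|\ge1$ or $|k|\Re\kappa\ge3/2$. Hence
\begin{equation}\label{Kbd}
|\cK F|_r+|\partial_r\cK F|_r\lesssim\int_r^\infty|F|_{r'}\,dr' .
\end{equation}
This is uniform in $\kappa\in\mathcal D$ if $F_{\pm1}=0$, and locally uniform in $\kappa\ne0$ in general.

Let $\psi_\kappa=e^{-\kappa r}(1+O(r^{-2}))$ be the Jost solution of $\psi''=(\kappa^2+V)\psi$, and let $\psi=\psi_\kappa/\psi_\kappa(r_0)$. The next lemma is uniform as $\kappa\to0$, where the cubic term becomes long range.

\begin{lem}\label{ext}
There is $s_0>0$ such that the following holds for all large $r_0$. For $0<|s|<s_0$, $|\arg s|<\pi/8$ and $\kappa\in\mathcal D$, equation \eqref{E} has a solution $W(s,\kappa)$ on $[r_0,\infty)$, even in $\vt$, with $W_1(r_0)=s$ and these properties.

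{\rm(a)} $|W|_r+|\partial_rW|_r\lesssim|s|$. The Cauchy data $d(s,\kappa)\in\mathcal B$ are holomorphic up to the boundary, and differ from those of $2s\psi\cos\vt$ by $O(|s|^2)$.

{\rm(b)} For real $s,\kappa$, the solution is real and $W,\partial_rW,\partial_\vt W\to0$ uniformly as $r\to\infty$.

{\rm(c)} For $\kappa\ne0$ there is $A=A(s,\kappa)\ne0$ with
\begin{equation}\label{volt}
W=2Ae^{-\kappa r}\cos\vt+\cK(VW+r^{-2}W^3).
\end{equation}
The function $A$ is holomorphic up to the boundary, injective in $s$, and positive for real $s,\kappa$.
\end{lem}

\begin{proof}
Put
\[
\chi(r)=\frac1{r(1+|\kappa|r)},\qquad\ell(r)=\int_{r_0}^r\chi,\qquad h(r)=\frac3{\psi(r)^2}\int_r^\infty\frac{\psi^4}{r'^2}\,dr' .
\]
Note that $r^{-2}\lesssim\chi$ and $\int_r^\infty\chi^2\le\chi(r)$. We have $\psi=ce^{-\kappa(r-r_0)}(1+O(r^{-2}))$, with $c=1+O(r_0^{-2})$. An integration by parts gives $|h|\lesssim\chi$. For $|\kappa|r\le1$ we also have $h=3c^2/r+O(|\kappa|^{1/2}r^{-1/2}+r^{-2})$. The integral of $\chi$ over $|\kappa|r\ge1$ is bounded, so
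\begin{equation}\label{hlog}
\int_{r_0}^rh=3c^2\ell(r)+O(1).
\end{equation}

We seek $W=2\psi a\cos\vt+v$, where $v$ is even, $v_{\pm1}=0$, and
\[
a=\Big(s^{-2}+\int_{r_0}^r(2h+p)\Big)^{-1/2}.
\]
Let $E=(W^3)_1-3\psi^3a^3$. The first harmonic of \eqref{E} is $(\psi^2a')'=-(\psi^2h)'a^3+r^{-2}\psi E$, and $a'=-a^3(h+p/2)$. It therefore suffices to solve
\begin{equation}\label{fix}
p=\frac2{\psi^2a^3}\int_r^\infty\big[\psi^2h\,(a^3)'+r'^{-2}\psi E\big]dr',\qquad v=\cK\big(Vv+r^{-2}P_{\ge3}W^3\big),
\end{equation}
where $P_{\ge3}$ removes the harmonics $\pm1$.

Let $q=|s|^{-2}+\ell$ and use the norm $\sup_r(|p|/\chi+rq|v|_r)$. On the unit ball, \eqref{hlog} shows that $\Re a^{-2}\approx|a|^{-2}\approx q$ if $s_0$ is small. Hence
\[
|(a^3)'|\lesssim q^{-5/2}\chi,\qquad|E|\lesssim|\psi|q^{-2}r^{-1},\qquad|W^3|_r\lesssim q^{-3/2}.
\]
Since $q$ increases, the right sides of \eqref{fix} are $O(q^{-1/2}\chi)$ and $O(q^{-1}r^{-2}+q^{-3/2}r^{-1})$. They define a holomorphic map of the unit ball into the ball of radius $C(s_0+r_0^{-1})$. By Cauchy's estimate this map is a contraction on the ball of radius $1/2$.

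By dominated convergence, the Fourier coefficients of the iterates starting from $0$ are holomorphic up to the boundary at each $r$. They converge uniformly, and (a) follows. In (b), the case $\kappa=0$ uses $\ell\to\infty$. For $\kappa\ne0$ the function $\ell$ is bounded, so $a$ has a non-zero limit, and \eqref{volt} holds with $A=a(\infty)/\psi_\kappa(r_0)$. By \eqref{Kbd} and Gronwall's inequality, \eqref{volt} has at most one solution with $|W|_r$ bounded. Thus $A$ determines $s$.
\end{proof}

For $A$ near $0$ and $\kappa$ near $\kappa_0$, equation \eqref{volt} can be solved directly by iteration, and $s=A\psi_\kappa(r_0)+O(A^3)$. So $W$ extends holomorphically to a full neighborhood of $(s,\kappa)=(0,\kappa_0)$, as an odd function of $s$.

\subsection{The Interior Problem}
For $\delta\ge0$ let $\mathcal X_\delta$ be the Banach algebra of functions with $u_k\in C[0,r_0]$ and norm
\[
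\|u\|_\delta=\sum_k\sup_{0\le r\le r_0}e^{\delta|k|(1+r)}|u_k(r)| .
\]
A solution of \eqref{E} on $(0,r_0]$ is \emph{regular} if $w=ru$ with $u\in\mathcal X_0$. For real $\Omega$, the Cauchy problem in $r$ has at most one solution with values in $\mathcal A$.

\begin{lem}\label{int}
Let $ru_*$ be a regular solution with frequency $\Omega_*>0$ and data $d_*\in\mathcal B$. Then $u_*\in\mathcal X_\delta$ for some $\delta>0$. There are holomorphic maps $u(d,\Omega)\in\mathcal X_\delta$ and $\Phi(d,\Omega)\in\mathcal A$, defined near $(d_*,\Omega_*)$ in $\mathcal B\times\C$, with these properties.

{\rm(a)} If $\Phi(d,\Omega)=0$, then $ru(d,\Omega)$ is a regular solution with data $d$. If also $D_d\Phi\,\dot d=0$, then the linearized equation has a solution with data $\dot d$ that vanishes at $r=0$.

{\rm(b)} If $\Omega$ is real and $d$ is the datum of a regular solution $ru$ with $\|u-u_*\|_0$ small, then $\Phi(d,\Omega)=0$.
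\end{lem}

\begin{proof}
Let $w=T(F,d,\Omega)$ be the solution with data $d$ of
\[
\partial_r^2w-\Omega^2\partial_\vt^2w-(1+V+3u_*^2)w=rF .
\]
Suppose that $u_*\in\mathcal X_\delta$, that $\Omega$ is near $\Omega_*$, and that $|\Im\Omega|\le\delta$. For $r'\ge r$ the kernel $\sin(k\Omega(r'-r))/(k\Omega)$ is $O(|k|^{-1}e^{\delta|k|(r'-r)})$. Gronwall's inequality gives
\[
\sum_k\sup_re^{\delta|k|(1+r)}\big(|kw_k|+|w_k'|\big)\lesssim\|F\|_\delta+\sum_ke^{\delta|k|(1+r_0)}\big(|kd_k^0|+|d_k^1|\big).
\]
The left side controls $\|\Pi w\|_\delta$, where
\[
(\Pi w)_k=r^{-1}\big[w_k(r)-w_k(0)(1-|k|r)_+\big].
\]
Consider the equation
\begin{equation}\label{intfix}
u=\Pi w,\qquad w=T(u^3-3u_*^2u,d,\Omega).
\end{equation}
It holds at $(u_*,d_*,\Omega_*)$, and the derivative of $\Pi w$ in $u$ vanishes there. So the implicit function theorem applies.

We first use it with $\delta=0$, $\Omega=\Omega_*$ and data $d_*(\vt+\xi)$, following the parameter trick of \cite{An}. The solution is holomorphic in $\xi$ near $0$, and for real $\xi$ it equals $u_*(r,\vt+\xi)$ by uniqueness. Its coefficients are therefore $e^{ik\xi}u_{*k}$ for complex $\xi$ too. Hence $u_*\in\mathcal X_\delta$ for small $\delta>0$.

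Now use it with such a $\delta<1/(4+4r_0)$. The operator $T$ is holomorphic in $\Omega$, being bounded and holomorphic in each coefficient. Set $\Phi=w|_{r=0}$. If $\Phi=0$ then $w=ru$, and \eqref{intfix} becomes \eqref{E}. The same reasoning applies to the derivative of \eqref{intfix} in $d$, which proves (a). A regular solution satisfies \eqref{intfix}, and for real $\Omega$ this equation has at most one solution near $u_*$ in $\mathcal X_0$. This proves (b).
\end{proof}

We abbreviate $\Phi(s,\kappa)=\Phi(d(s,\kappa),\sqrt{1-\kappa^2})$.

\subsection{A Priori Estimates}
Let $S$ be the set of $(s,\kappa)\in(0,s_0)\times[0,1)$ for which $d(s,\kappa)$ is the datum of a regular solution. Each point of $S$ gives a real solution $w=ru$ of \eqref{E} on $[0,\infty)$. By Lemma \ref{int} it is analytic in $\vt$, and hence $C^2$. Put $M(r)=\frac12\oint w^2$.

\begin{lem}\label{apriori}
On $S$, with constants depending only on $V$,
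\begin{equation}\label{virial}
\int_0^\infty\!\!\oint\Big(2(\partial_rw)^2+\frac{3w^4}{2r^2}\Big)dr=2\int_0^\infty rV'M\,dr\lesssim1,\qquad s^4\lesssim\frac1{\log(r_0/2)} .
\end{equation}
For each $\kappa_1<1$, the functions $u$ arising from $S\cap\{\kappa\le\kappa_1\}$ form a precompact subset of $\mathcal X_0$.
\end{lem}

\begin{proof}
Let
\[
\mathcal P(r)=\oint\Big((\partial_rw)^2+\Omega^2(\partial_\vt w)^2-(1+V)w^2-\frac{w^4}{2r^2}\Big).
\]
From \eqref{E} and Lemma \ref{ext}(b),
\begin{equation}\label{Mid}
\mathcal P(r)=\int_r^\infty\Big(2V'M-\oint\frac{w^4}{r'^3}\Big)dr',\qquad M''=\oint\Big(2(\partial_rw)^2+\frac{w^4}{2r^2}\Big)-\mathcal P .
\end{equation}
Since $M'(0)=M'(\infty)=0$, integration gives the identity in \eqref{virial}. Its left side is at least $6\|M/r\|_{L^2(dr)}^2$ and its right side is $O(\|M/r\|_{L^2(dr)})$. So both are bounded. In particular
\begin{equation}\label{Mr}
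M(r)\le\frac r2\int_0^\infty\!\!\oint(\partial_rw)^2\lesssim r,\qquad\mathcal P\le C .
\end{equation}

By \eqref{Mid}, $M''\ge2M^2/r^2-Cr^{-4}$ for $r\ge1$. So $\tilde M=M+Cr^{-2}$ is convex and decreases to $0$, and
\[
\int_2^\infty\frac{M^2}r\,dr\le\int_1^\infty(r-1)\tilde M''\,dr=\tilde M(1)\lesssim1 .
\]
Thus $\tilde M(r_0)^2\log(r_0/2)\le\int_2^\infty\tilde M^2r^{-1}dr\lesssim1$. As $s^2\le M(r_0)$, this proves \eqref{virial}.

For compactness, let constants depend on $r_0$ and $\kappa_1$. The data at $r_0$ are bounded in $\mathcal B$. The local energy
\[
e(\vt)=\int_0^{r_0}\Big(\Omega^2(\partial_\vt w)^2+(\partial_rw)^2+\frac{w^4}{2r^2}\Big)dr
\]
has bounded mean by \eqref{virial} and \eqref{Mr}, and $|e'|\lesssim1+e$ by \eqref{E}. So $e$ is bounded and $w^2\lesssim r$. Then $\mathcal P\le C$ bounds $\partial_rw$ and $\partial_\vt w$ in $L^2_\vt$, uniformly in $r\le r_0$.

Let $n(r)$ be the $L^2_\vt$ norm of $(\partial_r\partial_\vt w,\Omega\partial_\vt^2w)$. Differentiating \eqref{E} in $\vt$ gives $|n'|\lesssim r^{-1}\|\partial_\vt w\|_{L^2_\vt}$, so $n\lesssim1+|\log r|$. Since $\|\partial_\vt w(r)\|_{L^2_\vt}\le\int_0^rn$, a second use of the same inequality gives $n\lesssim1$. Thus $u$ and $F=r(u+Vu+u^3)$ are bounded in $H^1_\vt$, uniformly in $r$. From $w_k''+k^2\Omega^2w_k=F_k$ we get
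\[
\sup|u_k|\le\sup|w_k'|\lesssim|kd_k^0|+|d_k^1|+\int_0^{r_0}|F_k|\,dr .
\]
Hence $\sum k^2\sup|u_k|^2\lesssim1$. Also $|u_k'|\le\sup|w_k''|$ is bounded for each $k$. Precompactness follows.
\end{proof}

We now fix $r_0$ so large that $s\le s_0/2$ on $S$.

\begin{lem}\label{ends}
Let $(s_i,\kappa_i)\in S$ converge to $(s,\kappa)$. Then $(s,\kappa)\in S$ or $(s,\kappa)=(0,\kappa_0)$. Near any such point, $S$ is the set of real $(s,\kappa)$ with $s>0$, $\kappa\ge0$ and $\Phi(s,\kappa)=0$.
\end{lem}

\begin{proof}
We have $|\sin(k\Omega\tau)/(k\Omega)|\le|\tau|$. So on compact subsets of $(0,r_0]$ the Cauchy problem in $\mathcal A$ depends continuously on the data and on $\Omega\in[0,1]$, as long as the limiting solution exists.

\emph{The case $s=0$.} By Lemma \ref{ext}(a), $w/s_i\to2\psi\cos\vt$ locally uniformly on $(0,r_0]$, and $M\le C(r_1)s_i^2$ on $[r_1,\infty)$ for each $r_1>0$. Let $D=\int\oint(\partial_rw)^2$. By \eqref{virial} and \eqref{Mr}, $D\le Cr_1^3D+C(r_1)s_i^2$. Taking $r_1$ small gives $M\lesssim s_i^2r$, and so $\psi(0)=0$. Then $\psi/r$ is an eigenfunction if $\kappa>0$, and a zero resonance if $\kappa=0$. By (V2) and (V3), $\kappa=\kappa_0$.

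\emph{The case $s>0$, $\kappa=1$ is impossible.} Here $\Omega=0$, and the limit solves an ordinary differential equation for each $\vt$. Since $H>0$, the Jost solution $\psi_1$ is positive on $[0,\infty)$. Write the limit as $\psi_1a$. By \eqref{volt},
\begin{equation}\label{static}
a(r)=\alpha+\int_r^\infty\mathsf k(r,r')a(r')^3dr',\qquad\alpha=2A\cos\vt,\qquad\mathsf k(r,r')=\frac{\psi_1(r')^4}{r'^2}\int_r^{r'}\psi_1^{-2}\ge0 .
\end{equation}
The solution is odd and increasing in $\alpha$. Let $a_0$ be the solution for $\vt=0$, with maximal interval $(r_*,\infty)$. On this interval $a$ exists for all $\vt$ and is smooth in $\vt$. By \eqref{virial} and Fatou's lemma,
\begin{equation}\label{fatou}
\int_{r_*}^{r_0}\!\oint r^{-2}a^4\,dr<\infty .
\end{equation}
As $|a|\ge|\alpha|$, this forces $r_*>0$. So $a_0\to\infty$ as $r\downarrow r_*$.

For $\alpha>0$ we have $(\psi_1^2(a^3)')'\ge3a^2(\psi_1^2a')'$. Therefore
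\[
a^3\ge\alpha^3+\int_r^\infty3\mathsf ka^2\cdot a^3,\qquad\partial_\alpha a=1+\int_r^\infty3\mathsf ka^2\,\partial_\alpha a .
\]
By comparison, $\partial_\alpha a\le(a/\alpha)^3$. Integration in $\alpha$ gives $a^{-2}-a_0^{-2}\le\alpha^{-2}-(2A)^{-2}\lesssim\vt^2$ for $|\vt|\le1$. So $a\ge a_0/2$ for $|\vt|\le c/a_0$, and $\oint a^4\gtrsim a_0^3$. By \eqref{fatou}, $a_0^3$ is integrable near $r_*$. Then $a_0$ is bounded by \eqref{static}, a contradiction.

In all remaining cases $\kappa<1$. By Lemma \ref{apriori} and uniqueness, the functions $u$ converge in $\mathcal X_0$, and the limit gives a regular solution with data $d(s,\kappa)$. It is zero when $s=0$. The last claim now follows from Lemma \ref{int}.
\end{proof}

\subsection{The Global Branch}
\begin{prop}\label{branch}
If $K=\infty$, then for every $\kappa\in(0,\kappa_0)$ there is $s$ with $(s,\kappa)\in S$.
\end{prop}

\begin{proof}
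Use Lemma \ref{int} at $u_*=0$, $\Omega_*=\omega$. The map $\Phi$ is odd in $s$, and
\[
\Phi_1(s,\kappa)=s\big(\psi_\kappa(0)/\psi_\kappa(r_0)+O(s^2)\big).
\]
The Jost function $\psi_\kappa(0)$ has a simple zero at $\kappa_0$. So $\Phi_1/s=0$ defines an even real analytic function $\kappa(s)$. We claim that $\Phi(s,\kappa(s))\equiv0$.

Along this curve, let $w$ be given by \eqref{intfix} for $r\le r_0$ and by $W$ for $r\ge r_0$. Use $\rho=2\langle w_1/r,\varphi\rangle$ as parameter; it is odd and analytic in $s$, with non-zero derivative. The Taylor coefficients of $w$ in $\rho$ decay exponentially in $r$. We show by induction that $(w,\Omega^2)$ has the same Taylor series as the formal solution $(rU,\Omega^2)$ in \eqref{formal}.

The first order agrees. Suppose that $w-rU=\rho^jv+O(\rho^{j+2})$ and that the two values of $\Omega^2$ differ by $\nu\rho^{j-1}+O(\rho^{j+1})$. Since $\Pi(rU)=U$, we have $u^3=U^3+O(\rho^{j+2})$, and so
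\[
(-\partial_r^2+1+V+\omega^2\partial_\vt^2)v=\nu\,r\varphi\cos\vt .
\]
For $|k|\ge3$, the function $v_k$ is a decaying solution at the positive energy $k^2\omega^2-1$, so it vanishes. Also $v_1(0)=0$, because $\Phi_1=0$. Pairing with $r\varphi$ gives $\nu=0$, and then $v_1=0$ by the choice of $\rho$. This completes the induction. Thus the analytic function $\Phi=w|_{r=0}$ has zero Taylor series, which proves the claim.

By Lemma \ref{ends}, $S$ is a single arc near $(0,\kappa_0)$, and $S\cap\{\kappa>0\}$ is a closed real analytic subset of $(0,s_0)\times(0,1)$. It is a proper subset, since $s\le s_0/2$. Near each of its points, a proper real analytic subset of a planar domain consists of that point and an even number of arcs issuing from it. This follows from Puiseux's theorem; see also \cite{Su}. If $S$ missed a line $\kappa=\kappa_1$ with $0<\kappa_1<\kappa_0$, then $(S\cap\{\kappa>\kappa_1\})\cup\{(0,\kappa_0)\}$ would be a compact graph with exactly one vertex of odd degree. This is impossible.
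\end{proof}

\section{Singularities in the Frequency}\label{sec:sing}

\subsection{Continuation to the Imaginary Axis}
By Lemma \ref{ext}(c), near any point with $\kappa\ne0$ we may use $A$ in place of $s$. We then write $W(A,\kappa)$, $d(A,\kappa)$ and $\Phi(A,\kappa)$.

\begin{prop}\label{complex}
Suppose that $K=\infty$. Then there are a map $\Phi$ as in Lemma \ref{int}, a half disc $\mathcal D_1\subset\mathcal D\setminus\{0\}$ centered at a point $i\mu_1$ with $\mu_1>0$, and a nowhere vanishing function $A(\kappa)$ on $\mathcal D_1$, holomorphic up to the boundary, such that
\[
\Phi(A(\kappa),\kappa)=0,\qquad\kappa\in\mathcal D_1 .
\]
Moreover, for some Fourier coefficient $\phi$ of $\Phi$ and some $n_1\ge0$, the point $A(\kappa)$ is a simple zero of $\partial_A^{n_1}\phi(\cdot,\kappa)$ for all $\kappa\in\mathcal D_1$.
\end{prop}

\begin{proof}
By Lemma \ref{ends}, $S_0=\{s:(s,0)\in S\}$ is a compact real analytic subset of $(0,s_0)$. Hence it is finite. The points of $S$ with small $\kappa$ are close to $S_0\times\{0\}$. By Proposition \ref{branch}, there is $s_*\in S_0$ such that each neighborhood of $(s_*,0)$ contains points of $S$ with uncountably many values of $\kappa$. Let $\Phi$ be the map attached to $(s_*,0)$. Since $S_0$ is finite, some Fourier coefficient $\phi$ of $\Phi$ has $\phi(\cdot,0)\not\equiv0$.

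By Rouch\'e's theorem, for small $\kappa\in\mathcal D$ the function $\phi(\cdot,\kappa)$ has a fixed number of zeros $s_1(\kappa),\dots,s_{n_0}(\kappa)$, counted with multiplicity, in a small disc around $s_*$. By the residue formula, $\sum_iF(s_i(\kappa),\kappa)$ is holomorphic up to the boundary whenever $F$ is. By Newton's identities, so is
\[
\prod_iL\Phi(s_i(\kappa),\kappa)
\]
for each $L\in\mathcal A^*$. This product vanishes for uncountably many $\kappa>0$, so it vanishes identically. Finitely many proper subspaces cannot cover $\mathcal A^*$. Thus for each $\kappa$ one of the vectors $\Phi(s_i(\kappa),\kappa)$ is zero.

The number of distinct zeros is the rank of the matrix $(\sum_is_i^{a+b})_{0\le a,b<n_0}$. A minor which is not identically zero cannot vanish on a segment of the imaginary axis. So the rank attains its maximum at some $i\mu_1$ with $\mu_1>0$. On a small half disc around that point, the distinct zeros have constant multiplicities and are holomorphic up to the boundary. One of them is a zero of $\Phi$ for uncountably many interior $\kappa$, and hence for all $\kappa$. Passing to the coordinate $A$ preserves multiplicities.
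\end{proof}

\subsection{Resonances of the Tail}
At leading order in $1/r$, the tail is governed by the equation on the line without potential. Inserting $\sum c_{ab}e^{i(a-b)\vt-(a+b)\kappa r}$, with $a,b\ge0$ and $a+b$ odd, into $\partial_r^2u-\Omega^2\partial_\vt^2u-u=u^3$ gives
\begin{equation}\label{tree}
c_{10}=c_{01}=1,\qquad D_{ab}c_{ab}=C_{ab}\quad(a+b\ge3),
\end{equation}
where
\[
D_{ab}=(a-b)^2-1+4ab\kappa^2=\beta_{a-b}^2+(a+b)^2\kappa^2,\qquad C_{ab}=\sum_{\substack{a_1+a_2+a_3=a\\b_1+b_2+b_3=b}}c_{a_1b_1}c_{a_2b_2}c_{a_3b_3}.
\]
This is an expansion of the type studied in \cite{Ki}.

\begin{defn}
A number $\mu>0$ is a \emph{resonance of type $(p,n)$}, where $n>0$ and $p-n\ge3$ is odd, if the following holds at $\kappa=i\mu$. Among the pairs with $3\le a+b\le p+n$, the number $D_{ab}$ vanishes exactly at $(p,n)$ and $(n,p)$, and $C_{pn}\ne0$.
\end{defn}

\begin{lem}\label{arith}
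Every open interval in $(0,\infty)$ contains resonances with $p-n$ arbitrarily large.
\end{lem}

The proof is in Appendix \ref{appA}. For $\kappa$ near $i\mu$ we take the branch of $\beta_k$ which is positive at $i\mu$. Given a solution $w$ at $\kappa=i\mu$, define solutions of the linearized equation by the Volterra equations
\begin{equation}\label{Psi}
\Psi^k=e^{-i\beta_kr}\cos k\vt+\cK(Q\Psi^k),\qquad Q=V+3r^{-2}w^2,\qquad k=1,3,5,\dots
\end{equation}
For $w=W$, equation \eqref{volt} gives $\partial_AW=2\Psi^1$.

\begin{prop}\label{log}
Let $\mu$ be a resonance of type $(p,n)$, let $J=p+n-2$, and let $A_*=A(s,i\mu)$ for some $s$. Let $\kappa=i\mu+\varepsilon$ with $\varepsilon>0$ small, and let $A$ be near $A_*$. Then $\partial_\kappa^ld(A,\kappa)$ for $l<J$, and $\partial_\kappa^Jd(A,\kappa)/\log(1/\varepsilon)$, are bounded in $\mathcal B$. As $(A,\varepsilon)\to(A_*,0)$, the latter converges to a non-zero multiple of the Cauchy data of $\Psi^{p-n}$.
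\end{prop}

\begin{proof}
\emph{Step 1: expansion at infinity.} For $a+b$ odd and $j\ge a+b-1$ let
\[
\mathfrak m_{abj}=A^{a+b}e^{i(a-b)\vt-(a+b)\kappa r}r^{-j}.
\]
The operator $\mathcal L=\partial_r^2-\Omega^2\partial_\vt^2-1$ acts by
\[
\mathcal L\mathfrak m_{abj}=D_{ab}\mathfrak m_{abj}+2j(a+b)\kappa\,\mathfrak m_{a,b,j+1}+j(j+1)\mathfrak m_{a,b,j+2}.
\]
The product of $r^{-2}$ and three such monomials is again one, with $a+b\ge3$. It has $j=a+b-1$ exactly when all three factors do. Since $D_{ab}(i\mu)\ne0$ for $3\le a+b\le J+1$, induction on $j$ gives a finite sum
\[
w^0=2Ae^{-\kappa r}\cos\vt+\sum_{a+b\ge3,\ j\le J}c_{abj}(\kappa)\mathfrak m_{abj}
\]
whose error is
\[
E:=Vw^0+r^{-2}(w^0)^3-\mathcal Lw^0=\sum_{3\le a+b\le J+2}e_{ab}(\kappa)\mathfrak m_{a,b,J+1}+\tilde E,\qquad|\partial_\kappa^l\tilde E|_r\lesssim r^{l-J-2}.
\]
All coefficients are holomorphic near $i\mu$. The coefficients $c_{a,b,a+b-1}$ obey \eqref{tree}, so $e_{ab}=C_{ab}$ when $a+b=J+2$.

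\emph{Step 2: the forcing.} With $\lambda_\pm=\pm i\beta_{a-b}-(a+b)\kappa$ we have $\Re\lambda_\pm\le0$ and
\[
\cK\mathfrak m_{a,b,J+1}=\frac{A^{a+b}e^{i(a-b)\vt-(a+b)\kappa r}}{2i\beta_{a-b}}\int_0^\infty\frac{e^{\lambda_+\tau}-e^{\lambda_-\tau}}{(r+\tau)^{J+1}}\,d\tau .
\]
Each $\kappa$-derivative produces at most one factor $r$ or $\tau$. So $|\partial_\kappa^l\cK E|_r\lesssim r^{l-J}$ for $l<J$. For $l=J$ all terms are bounded, except possibly those in which every derivative falls on $e^{\lambda_\pm\tau}$. For these we use
\[
\int_0^\infty\frac{e^{\lambda_\pm\tau}\tau^J}{(r+\tau)^{J+1}}\,d\tau=\log_+\frac1{|\lambda_\pm|r}+O(1),
\]
which follows by integrating by parts on $\tau>1/|\lambda_\pm|$.

Since $\lambda_+\lambda_-=D_{ab}$, the only exponent vanishing at $i\mu$ is $\lambda_+$ for $\{a,b\}=\{p,n\}$. With $k=p-n$, its derivative there is $\lambda_+'=k^2/(p+n)-(p+n)\ne0$. So $\partial_\kappa^J\cK E/\log(1/\varepsilon)$ is bounded, and for each $r$ it tends to
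\begin{equation}\label{source}
c\,e^{-i\beta_kr}\cos k\vt,\qquad c=\frac{C_{pn}A_*^{p+n}(\lambda_+')^J}{i\beta_k}\ne0 .
\end{equation}
The corresponding statements hold for the $r$-derivatives.

\emph{Step 3: the remainder.} The difference $v=W-w^0$ satisfies
\[
v=\cK E+\cK\big[Vv+r^{-2}(3(w^0)^2v+3w^0v^2+v^3)\big].
\]
Gronwall's inequality gives $|v|_r\lesssim r^{-J}$, uniformly for $\kappa\in\mathcal D$ near $i\mu$.

The $l$-th $\kappa$-derivatives of $\sin(\beta_k\tau)/\beta_k$ and $\cos\beta_k\tau$ are $O(|k|^l\langle\tau\rangle^le^{|k|\varepsilon\tau})$, for all odd $k$. To absorb the powers of $k$, at each of the $J$ steps below we slightly lower the constant $1$ in the exponent of $|\cdot|_r$, keeping it above $3/4$. For fixed $\varepsilon>0$, Cauchy's estimate on a disc of radius $c\varepsilon/r$ shows that $\sup_rr^{J-l}|\partial_\kappa^lv|_r$ is finite.

Let $1\le l\le J$, and suppose that $|\partial_\kappa^iv|_r\lesssim r^{i-J}$ for $i<l$, uniformly in $\varepsilon$. Since $|\partial_\kappa^iw^0|_r\lesssim r^i$, the Leibniz rule gives
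\[
\partial_\kappa^lv=\partial_\kappa^l(\cK E)+\cK\big[(V+3r^{-2}W^2)\partial_\kappa^lv\big]+O(r^{l-J-1}).
\]
Gronwall's inequality now yields $|\partial_\kappa^lv|_r\lesssim r^{l-J}$ if $l<J$, and $|\partial_\kappa^Jv|_r\lesssim\log(1/\varepsilon)$. By \eqref{Kbd} the $r$-derivatives obey the same bounds.

Divide the equation for $l=J$ by $\log(1/\varepsilon)$. Its Volterra series converges uniformly, and each term has a limit by dominated convergence. By \eqref{source} and \eqref{Psi} the limit is $c\Psi^{p-n}$. The data of $w^0$ are holomorphic near $i\mu$, so the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}
By Theorem \ref{dyn} it suffices to show that $K<\infty$. Suppose not, and take $\Phi$, $\mathcal D_1$ and $A(\kappa)$ from Proposition \ref{complex}.

For $\mu$ near $\mu_1$, Lemma \ref{int}(a) extends $W(A(i\mu),i\mu)$ to a regular solution $w=ru$ on $[0,\infty)$, with $u$ bounded in $\mathcal X_\delta$. So $Q=V+3u^2$ satisfies
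\[
\int_0^\infty\sum_l(1+|l|)|Q_l(r)|\,dr\lesssim1 .
\]
All $\beta_l$ are real and $\beta_l\approx|l|$. Therefore \eqref{Psi} defines $\Psi^k$ on all of $[0,\infty)$, and $\Psi^k(0)\in\mathcal A$ depends continuously on $\mu$. For odd $k$ and even $l$ we have $k\le|k\pm l|(1+|l|)$. Hence $\cK(Qe^{-i\beta_kr}\cos k\vt)=O(1/k)$ in $\mathcal A$, uniformly in $r$. By Gronwall's inequality,
\begin{equation}\label{high}
\Psi^k(0)=\cos k\vt+O(1/k)\quad\text{in }\mathcal A,\quad\text{uniformly for $\mu$ near $\mu_1$.}
\end{equation}

Let $\mu$ be a resonance of type $(p,n)$ near $\mu_1$, and let $\kappa=i\mu+\varepsilon$. By Proposition \ref{log} and Cauchy's estimate in $A$, the derivatives $\partial_A^i\partial_\kappa^l\Phi$ are $O(1)$ for $l<J$ and $O(\log(1/\varepsilon))$ for $l=J$. Since $A(\kappa)$ is a simple zero of $\partial_A^{n_1}\phi$, implicit differentiation gives the same bounds for $A^{(l)}(\kappa)$. Differentiating $\Phi(A(\kappa),\kappa)=0$ exactly $J$ times, we obtain
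\[
D_d\Phi\,\big[A^{(J)}(\kappa)\,\partial_Ad+\partial_\kappa^Jd\big]=O(1).
\]
Divide by $\log(1/\varepsilon)$ and let $\varepsilon\to0$ along a subsequence. By Proposition \ref{log}, $D_d\Phi$ annihilates the data of $\Psi^{p-n}-\alpha\Psi^1$ for some $\alpha\in\C$. By Lemma \ref{int}(a),
\begin{equation}\label{parallel}
\Psi^{p-n}(0)=\alpha\,\Psi^1(0)\quad\text{at every resonance $\mu$ near $\mu_1$,}
\end{equation}
where $\alpha$ depends on the resonance.

By Lemma \ref{arith}, \eqref{high} and \eqref{parallel}, there is $\mu_2$ near $\mu_1$ at which $\Psi^1(0)\ne0$. Choose resonances tending to $\mu_2$ for which $k=p-n\to\infty$. The corresponding numbers $\alpha$ are bounded, so the right side of \eqref{parallel} converges in $\mathcal A$ along a subsequence. By \eqref{high}, so does $\cos k\vt$, which is false. Hence $K<\infty$. \qed

\appendix
\section{A Congruence for the Resonant Coefficients}\label{appA}
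\begin{proof}[Proof of Lemma \ref{arith}]
Fix coprime odd integers $0<d<c$. By Dirichlet's theorem there are infinitely many primes $p>c^2$ with $dp\equiv1\pmod c$. Put
\[
n=\frac{dp-1}c,\qquad\mu^2=\frac{(p-n)^2-1}{4pn}.
\]
Then $n$ is even, $0<n<p$, and $D_{pn}(i\mu)=0$. As $p\to\infty$, we have $p-n\to\infty$ and $\mu^2\to(c-d)^2/(4cd)$. These limits are dense in $(0,\infty)$. So it suffices to show that $\mu$ is a resonance of type $(p,n)$.

We work in the ring of rationals with denominator prime to $p$, and $\equiv$ denotes congruence modulo $p$. We have $nc\equiv-1$ and $c^2\not\equiv1$. Thus $n^2\not\equiv1$, and $p\mu^2$ is a unit.

\emph{The denominators.} Let $3\le a+b\le p+n$. If $ab=0$, then $D_{ab}=(a+b)^2-1\ne0$. If $p\nmid ab$, then $pD_{ab}$ is a unit. Up to symmetry, the remaining pairs are $(p,b)$ with $b$ even and $0<b\le n$. For these,
\begin{equation}\label{Dp}
D_{pb}\equiv b^2-1-b(n-n^{-1})\equiv(b-n)(b-c).
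\end{equation}
Since $c<p$ is odd, this is a unit for $b<n$. So $D_{ab}$ vanishes only at $(p,n)$ and $(n,p)$.

\emph{The numerator.} Multiply $c_{ab}$ by $8^{(a+b-1)/2}$, so that \eqref{tree} becomes $D_{ab}c_{ab}=8C_{ab}$. An odd number $a$ is an ordered sum of three positive odd numbers in $(a^2-1)/8$ ways. Hence $c_{a0}=c_{0a}=1$. By induction, $c_{ab}\equiv0$ for $0<a<p$ and $0<b\le n$, because $1/D_{ab}\equiv0$ there.

Let $L=n/2$ and $g_l=c_{p,2l}$ for $0\le l<L$. By \eqref{Dp} these numbers belong to our ring, and $g_0=1$. Consider $C_{p,2l}$ with $1\le l\le L$. A product in which all $a_i<p$ vanishes modulo $p$, unless all three factors lie on the axes. In that case the number of factors with $a_i>0$ is odd, since $p$ is odd. It is not one, because $a_i<p$, and it is not three, because $l>0$. So only products with some $a_i=p$ contribute, and
\[
C_{p,2l}\equiv3\sum_{i<l}(l-i)g_i .
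\]
Put $\delta=c/2-L$. By \eqref{Dp},
\begin{equation}\label{grec}
(L-l)(L-l+\delta)g_l\equiv6\sum_{i<l}(l-i)g_i,\qquad1\le l<L .
\end{equation}
Suppose that $C_{pn}\equiv0$. Then \eqref{grec} also holds for $l=L$, with zero on the left.

Define $h_0=(1+\delta)(2+\delta)$ and $h_j=6(\delta+2j)$ for $j\ge1$. Direct summation gives
\begin{equation}\label{hrec}
6\sum_{i<j}(j-i)h_i=6j(j+\delta)(2j+\delta)=j(j+\delta)h_j .
\end{equation}
Multiply \eqref{grec} by $h_{L-l}$ and sum over $1\le l\le L$. By \eqref{hrec}, all terms with $g_1,\dots,g_{L-1}$ cancel, and we are left with
\[
0\equiv L(L+\delta)h_L=\tfrac34\,nc\,(n+c).
\]
But $nc\equiv-1$ and $c(n+c)\equiv c^2-1\not\equiv0$. This contradiction shows that $C_{pn}\ne0$.
\end{proof}

The closed forms for $c_{a0}$ and $h_j$ reflect the explicit one-dimensional soliton and its reflectionless linearization. The same facts are used to compute threshold tree amplitudes in \cite{Br,Vo}.

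\section{A Potential with $K\ge2$}\label{appB}
Let $V$ be radial and $3\omega>m$. Put $\mathsf L=-\partial_r^2+V$ and $g=r\varphi^3$. Let $e_\xi$ be a non-zero solution of $\mathsf Le_\xi=\xi^2e_\xi$ with $e_\xi(0)=0$. Then \eqref{FGR} fails exactly when
\[
F(\xi)=\int_0^\infty e_\xi\,g\,dr
\]
vanishes at $\xi^2=9\omega^2-m^2$. The function $F$ does not depend on $m$, and $\xi$ takes every positive value as $m$ varies.

First take $V=-4$ for $r<1$ and $V=0$ for $r>1$. Since $\pi/2<2<\pi$, this well has exactly one eigenvalue and satisfies (V2). Normalize $e_\xi=\sin(r\sqrt{\xi^2+4})$ on $[0,1]$; then $e_\xi$ is uniformly bounded for $\xi\ge1$. The function $g$ is $C^1$ and piecewise smooth, $g(0)=\mathsf Lg(0)=0$, and $\mathsf Lg$ jumps by $-8g(1)$ at $r=1$. Two applications of Green's formula give
\[
\xi^4F(\xi)=-8g(1)\,\xi\cos\xi+O(1),\qquad\xi\to\infty .
\]
So $F$ takes both signs. Now smooth the well in a thin layer around $r=1$. The spectral assumptions persist, and so do the signs of $F$ at two fixed points. The resulting potential $V\in C_c^\infty$ has $F(\xi)=0$ for some $\xi>0$. For the corresponding mass, $2\le K<\infty$ by Section \ref{sec:proof}.

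\end{document}
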